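\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dR}{M_{\mathrm{dR}}}
\newcommand{\Hod}{M_{\mathrm{Hod}}}
\newcommand{\Dol}{M_{\mathrm{Dol}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
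\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Flat bundles on pairs of Riemann surfaces and simultaneous uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove a simultaneous uniformization theorem for holomorphic vector bundles. Let $X$ and $Y$ be distinct marked Riemann surfaces of genus $g\geq 2$, with equal or opposite orientations. We show that every algebraic Lagrangian in the moduli space of $\SL_n$-connections on $X$ meets every algebraic Lagrangian in the corresponding space for $Y$, at infinitely many points of the character variety. This extends existence theorems of Bers and Baba for projective structures. It follows that two bundles with trivial determinant on $X$ and $Y$ underlie a common irreducible local system if and only if each admits an irreducible holomorphic connection. This covers all stable bundles, the trivial bundle, and opers of every rank.
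\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The problem of prescribing a local system by holomorphic data on two Riemann surfaces at once goes back to Bers \cite{Be}. He proved that two marked Riemann surfaces $X$ and $Y$ of genus $g\geq2$ and of opposite orientations are uniformized by a single quasi-Fuchsian group. In particular they carry projective structures with the same holonomy. Baba \cite{Ba1} showed that this last statement remains true when $X$ and $Y$ are distinct and equally oriented. He later proved that in both cases there are infinitely many such pairs of projective structures \cite[Theorem B]{Ba2}.

A projective structure amounts to a holomorphic connection on one particular bundle of rank two. These results are therefore the first case of a general question: which pairs of holomorphic bundles on $X$ and $Y$ are induced by the same local system? The analogy between the uniformization of curves and that of bundles has been pursued by Florentino \cite{Fl} for Schottky uniformization, and by Takhtajan \cite{Ta}, who constructed a local analogue of quasi-Fuchsian projective connections. When the orientations are opposite, the inverse function theorem realizes all pairs close to one induced by an irreducible unitary local system. As far as we know, the global question has remained open for stable bundles, for the trivial bundle, and for opers of rank at least three.

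The difficulty is that the question is transcendental. The connections on a fixed bundle form an algebraic Lagrangian in the de Rham moduli space. The de Rham spaces of $X$ and $Y$ are both biholomorphic to the character variety, but the two algebraic structures differ, and there is no common compactification in which to count intersections. The tools available in rank two, such as grafting and measured laminations, have no ready substitute in general.

In this article we answer the question completely for irreducible local systems. We look for intersection points near infinity. There one expects the moduli space to resemble an algebraic torus attached to a spectral curve, as in the work of Gaiotto--Moore--Neitzke \cite{GMN}; see also \cite{KNPS, Mo}. We prove a weak form of this picture, valid near most points, and show that it suffices.

\subsection{Main results}
Let $M$ be the $\SL_n(\C)$-character variety of a closed surface of genus $g\geq 2$, where $n\geq2$. Its dimension is $2N$, with $N=(n^2-1)(g-1)$. We write $\ell(\rho)$ for the logarithmic size of $\rho\in M$ (see Section \ref{notation}). Algebraic Lagrangians are only required to be locally closed (Definition \ref{lagr}). The following is Theorem \ref{main} in the body of the paper.

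\begin{theorem}\label{intro1}
Let $X$ and $Y$ be distinct marked Riemann surfaces, of equal or opposite orientations. Let $W\subset\dR(X)$ and $W'\subset\dR(Y)$ be algebraic Lagrangians. Then there is $c>0$ such that, for all large $t$, the subsets $W$ and $W'$ of $M$ meet transversely in at least $c\,t^{2N}$ points with $\ell\leq t$. The intersection is Zariski dense in $W$ and in $W'$.
\end{theorem}

Let us explain the proof. The twistor family of Hitchin's moduli space identifies a large region of $M$, of size $1/\lambda$, with a bounded region in the space of Higgs bundles on $X$. The same holds for $Y$. The two K\"ahler forms obtained in this way agree with $\pm$ the real part of the Goldman form, up to the differential of a one-form of size $1/\lambda$. In the spirit of Gromov's K\"ahler hyperbolicity \cite{Gr}, this bounds the volume of the graph of the transition map. We deduce that near most Hitchin fibres the rescaled transition map becomes \emph{affine} as $\lambda\to0$.

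On the algebraic side, we show that every Lagrangian degenerates to a cone which surjects onto the Hitchin base. In the affine model, $W$ and $W'$ then become fibres of two projections onto abelian varieties. These fibres meet as soon as two Hodge structures on the same vector space are transverse. For opposite orientations this is a matter of signs. For equal orientations we prove it using the Ax--Schanuel theorem of Bakker--Tsimerman \cite{BT} and an energy comparison along the Teichm\"uller map.

\begin{remark}
Solving a transcendental system near infinity, where it is almost linear, is also the strategy of Brownawell--Masser \cite{BM} for exponential equations. Our method finds only the intersection points which are visible in the affine model. It gives no upper bound, and we make no claim about the discreteness of the whole intersection, which is studied in \cite{Ba1} for projective structures.
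\end{remark}

\subsubsection*{Simultaneous uniformization of bundles}
Theorem \ref{intro1} shows that the obvious obstruction to the question above is the only one. See Corollary \ref{bundles} for arbitrary determinants.

\begin{theorem}
Let $E$ and $E'$ be holomorphic bundles of rank $n$ with trivial determinant on distinct marked Riemann surfaces $X$ and $Y$. They are induced by a common irreducible local system if and only if each admits a holomorphic connection with irreducible monodromy. In that case there are infinitely many such local systems.
\end{theorem}

No stability or genericity assumption is made on the bundles or on the surfaces. We discuss stable bundles, opers and differential systems in Section \ref{final}.

\section{Preliminaries}

\subsection{Notations and conventions}\label{notation}
We fix a closed connected oriented surface $\Sigma$ of genus $g\geq2$, and set $M=\mathrm{Hom}(\pi_1\Sigma,\SL_n(\C))/\!/\SL_n(\C)$. The locus $M^\circ$ of irreducible representations is a connected complex manifold of dimension $2N$. It carries the holomorphic symplectic form $\Omega(\xi_1,\xi_2)=\int_\Sigma\tr(\xi_1\wedge\xi_2)$ of Goldman \cite{Go}. We fix a finite symmetric generating set of $\pi_1\Sigma$. Then $\ell(\rho)$ is the infimum, over representatives of $\rho$, of $\max_s\log\|\rho(s)\|$, where $s$ runs over the generators.

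A \emph{marked Riemann surface} $X$ is a complex structure on $\Sigma$, and two are \emph{distinct} if they are not isotopic. We set $e_X=1$ if $X$ induces the given orientation, and $e_X=-1$ otherwise. Each Riemann surface is given a conformal metric. Objects attached to the second surface $Y$ are marked with a prime. The letters $C$ and $c$ denote positive constants which do not depend on the parameter $\lambda$ below.

\subsubsection{Preliminaries on Hitchin's equations}
Let $\cM$ be the moduli space of irreducible solutions $(A,\Phi)$ of the $\mathrm{SU}(n)$ equations $F_A+[\Phi,\Phi^*]=0$, $\db_A\Phi=0$ on $X$ \cite{Hi1, Si1}. It is hyperk\"ahler, with metric $\mathsf g$. Let $I$ be the complex structure in which it parametrizes stable Higgs bundles. On tangent vectors $(a,\varphi)$ put
$$
\omega=-\int_X\tr(a_1\wedge a_2+\varphi_1\wedge\varphi_2^*+\varphi_1^*\wedge\varphi_2),\qquad
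\theta=\int_X\tr(\Phi\wedge a),\qquad \sigma=d\theta .
$$
Then $\omega$ is the K\"ahler form of $I$, and $\sigma$ is a holomorphic symplectic form. The Hitchin map is
$$
h=(\tr\Phi^2,\dots,\tr\Phi^n):\cM\to B=\bigoplus_{j=2}^nH^0(X,K_X^j).
$$
It is equivariant for the $\C^*$-action which scales $\Phi$. The formulas show that $|\theta|_{\mathsf g}$ and $|dh|_{\mathsf g}$ are bounded wherever $\sup|\Phi|$ is bounded.

For $\lambda\in(0,1]$ the connection $\nabla_\lambda=d_A+\lambda^{-1}\Phi+\lambda\Phi^*$ is flat, and its monodromy defines a diffeomorphism $\cM\to M^\circ$ \cite[\S4]{Si2}. The complex structure of $M^\circ$ corresponds to a point $I_\lambda$ of the twistor sphere with $|I_\lambda-I|_{\mathsf g}\leq2\lambda$. \emph{Once $\lambda$ is fixed, we use this diffeomorphism to regard $\Phi,\mathsf g,\omega,\theta,h$ as defined on $M^\circ$.} Substituting $\xi=a+\lambda^{-1}\varphi+\lambda\varphi^*$ in $\Omega$ gives $e_X\Omega=\lambda^{-1}\sigma-\omega-\lambda\bar\sigma$. With $\kappa=(\lambda+\lambda^{-1})/2$, this reads
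\begin{equation}\label{forms}
\omega=-e_X\Re\Omega+(\lambda^{-1}-\lambda)\,d\Re\theta,\qquad e_X\Im\Omega=2\kappa\,d\Im\theta .
\end{equation}
We denote by $\vol$ the Liouville measure of $\Im\sigma$. On $M^\circ$ it is $(2\kappa)^{-2N}$ times the Liouville measure of $\Im\Omega$. In particular it does not depend on $X$.

For $\Phi=\beta\,dz$ set $\|\Phi\|^2=\int\tr(\beta\beta^*)\,dx\,dy$. Replacing $\tr(\beta\beta^*)$ by the sum of the squared moduli of the eigenvalues of $\beta$ gives a quantity $Q(h(\Phi))$. The function $Q$ on $B$ is continuous, positive away from $0$, and satisfies $Q(t\cdot b)=|t|^2Q(b)$. The Bochner formula for $|\Phi|^2$ gives
\begin{equation}\label{bochner}
\int_X|\nabla_A\Phi|^2+|[\Phi,\Phi^*]|^2\leq C\|\Phi\|^2,\qquad \sup|\Phi|\leq C\|\Phi\| .
\end{equation}
The difference between the two integrands above lies between $0$ and $C|[\beta,\beta^*]|$ \cite{He}. Hence
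\begin{equation}\label{henrici}
Q(h)\leq\|\Phi\|^2\leq Q(h)+C\big(1+\sqrt{Q(h)}\big).
\end{equation}
So $\sup|\Phi|$ is bounded if and only if $h$ is. Finally, Gronwall's inequality for $\nabla_\lambda$ gives
\begin{equation}\label{gronwall}
\ell(\rho)\leq C\lambda^{-1}\sup|\Phi| .
\end{equation}

Any subset of $\cM$ on which $h$ is bounded has finite volume. Indeed, for $\lambda=1$ it is relatively compact in $M$ by (\ref{gronwall}), and $\Omega$ extends to a regular form on a resolution of $M$ \cite[Theorem 1.1]{BS}.

\subsubsection{Preliminaries on $\lambda$-connections}
Let $\lambda:\Hod\to\C$ be the moduli space of semistable $\SL_n$ $\lambda$-connections on $X$. It has a $\C^*$-action covering the standard one on $\C$. Its fibre over $1$ is $\dR=\dR(X)$, which is biholomorphic to $M$, and its fibre over $0$ is the Higgs moduli space $\Dol$. We use three results of Simpson.
\begin{enumerate}
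\item The map $(A,\Phi,\lambda)\mapsto(\db_A+\lambda\Phi^*,\lambda\partial_A+\Phi)$ is a diffeomorphism from $\cM\times\C$ onto the stable locus of $\Hod$ \cite[\S4]{Si2}.
\item The geometric quotient $\overline{M}=(\Hod\setminus h^{-1}(0))/\C^*$ is a complete variety. It is the union of $\dR$ and of the boundary $(\Dol\setminus h^{-1}(0))/\C^*$ \cite[\S11]{Si2}, \cite{dCZ}.
\item The GIT construction \cite{Si1} gives an ample line bundle $\cL$ on $\dR$. Its pullback to the base of a family of connections $\mathcal E$ is a tensor product of powers of determinants of cohomology of twists $\mathcal E(m)$.
\end{enumerate}

\subsubsection{Preliminaries on the Hitchin system}
Let $B^\circ\subset B$ be the locus where the spectral curve $S_b\to X$ is smooth. Over $B^\circ$ the map $h$ is a proper submersion. Its fibres $P_b$ are Lagrangian for $\sigma$, and are torsors under the Prym varieties of $S_b\to X$ \cite{Hi2, BNR}. An \emph{adapted chart} is a holomorphic coordinate system $(\lambda,p,q)\in\C\times B\times\C^N$ on $\Hod$, near a point of some $P_b$, such that $p=h$ on $\Dol$.

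The spaces $H_b=H^1(P_b,\R)$ form a polarized variation of Hodge structure of weight one. The polarization $\langle\,,\rangle$ is dual to the class of $\omega|_{P_b}$. Define $J=J_b$ by $H_b^{1,0}=\{Jw+iw : w\in H_b\}$, and fix the sign of the polarization so that $\langle w,Jw\rangle>0$. Write
$$
[\theta|_{P_b}]=\xi(b)+iv(b)\in H_b^{1,0}.
$$
Since $d\theta=\sigma$, the derivative of this class is an isomorphism $T_bB\to H_b^{1,0}$. Hence $v$ is a local real analytic coordinate on $B^\circ$, in which the complex structure is $J$, and
\begin{equation}\label{special}
d\xi=J,\qquad \xi=Jv,\qquad Q=c_0\langle v,\xi\rangle .
\end{equation}
Here $c_0>0$ depends only on $n$ and $g$. The last identity holds because $\theta|_{P_b}$ corresponds to the tautological one-form on $S_b$, and $[\omega|_{P_b}]$ is a fixed multiple of the theta class; see \cite{BNR, BH}.

\begin{lemma}\label{mono}
The monodromy of $H$ over $B^\circ$ is Zariski dense in the symplectic group. Every fibre of the period map is a countable union of $\C^*$-orbits.
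\end{lemma}

\begin{proof}
If $(g,n)\neq(2,2)$, the monodromy is generated by transvections in vanishing cycles, which span $H_b$ and form a single orbit \cite{Bar}. Such a group is Zariski dense \cite[\S4.4]{De}. If $(g,n)=(2,2)$ and $X$ is the curve $y^2=f(x)$, then $P_b$ is isogenous to the Jacobian of $u^2=f(x)r(x)$, where $r$ is the quadratic polynomial corresponding to $b$. Moving one root of $r$ already gives Zariski dense monodromy \cite[Theorem 10.1.16]{KS}.

On a fibre of the period map, the Jacobian of $S_b$ stays in one isogeny class. By the theorems of Torelli and de Franchis, only countably many covers $\pi:S_b\to X$ occur. Given the cover, $b$ is determined by a traceless section of $\pi^*K_X$. Such sections form a line, because $\pi_*\pi^*K_X=K_X\oplus\mathcal O\oplus K_X^{-1}\oplus\cdots\oplus K_X^{2-n}$.
\end{proof}

\section{Lagrangians at infinity}

In this section we show that an algebraic Lagrangian approaches almost every Hitchin fibre, and that it does so as a graph over the base.

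\begin{definition}\label{lagr}
An \emph{algebraic Lagrangian} in $\dR(X)$ is an irreducible locally closed algebraic subvariety $W$ of dimension $N$, contained in $M^\circ$, on whose smooth locus $\Omega$ vanishes.
\end{definition}

\begin{lemma}\label{chern}
Let $V^\circ$ be a smooth connected variety, and let $u:V^\circ\to\dR$ be a morphism whose image meets $M^\circ$. If $u^*\Omega=0$ on $u^{-1}(M^\circ)$, then $c_1(u^*\cL)=0$ in $H^2(V^\circ,\Q)$.
\end{lemma}

\begin{proof}
We show that $u^*\cL$ has degree zero on every smooth map $T\to V^\circ$ from a closed oriented surface. By general position, we may assume that $T$ meets $u^{-1}(M\setminus M^\circ)$ in finitely many points, and that near each of them the map is holomorphic in some local coordinate. We are free to replace $T$ by a branched cover.

After doing so, the map $T\to M$ lifts to a smooth map $T\to\mathrm{Hom}(\pi_1\Sigma,\SL_n(\C))$. Near the special points this holds because a holomorphic disc in an affine GIT quotient lifts after a ramified base change. Over $M^\circ$ the quotient map is a principal $\mathrm{PSL}_n(\C)$-bundle. So the obstruction to extending these local lifts lies in the finite group $\pi_1\mathrm{PSL}_n(\C)$, and a further branched cover kills it.

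The lift gives an $\SL_n$-bundle on $T\times\Sigma$, with a connection which is flat along $\Sigma$. Let $F$ be its curvature. By the families index theorem, the degree of $\cL$ on $T$ is a constant multiple of $\int_{T\times\Sigma}\tr(F\wedge F)$. Away from the special points, $\int_\Sigma\tr(F\wedge F)$ is a constant multiple of the pullback of $\Omega$, which is zero.
\end{proof}

\begin{proposition}\label{big}
Let $W$ be an algebraic Lagrangian, and let $\mathcal W$ be the closure of $\C^*\cdot W$ in $\Hod$. Then $h(\mathcal W\cap\Dol)$ contains $B\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $\mathbb P(B)=(B\setminus\{0\})/\C^*$ and $d=n!$. The boundary of $\overline M$ maps to $\mathbb P(B)$, and it is the support of an effective Cartier divisor with local equations $\lambda^d/\tilde f$. Here $f$ is a polynomial of weight $d$ on $B$ which is non-zero at the given point, and $\tilde f$ is a homogeneous extension of $f\circ h$ to an invariant affine open subset of $\Hod$. On the boundary, the associated line bundle is the pullback of the ample bundle $\mathcal O(d)$ on $\mathbb P(B)$.

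Embed $\dR$ in a projective space using a power of $\cL$. Choose a smooth projective variety $V$, birational to $W$, on which the maps to this projective space and to $\overline M$ are both morphisms. Let $\overline\cL$ be the pullback of the hyperplane class; it is big. Let $D=\sum m_jD_j$ be the pullback of the boundary divisor. It is nef, since it is effective and its restriction to its support is pulled back from an ample class.

By Lemma \ref{chern}, $c_1(\overline\cL)$ vanishes on $V\setminus D$. It is therefore a rational combination of the classes $[D_j]$. Thus $mD-\overline\cL$ is numerically equivalent to an effective $\Q$-divisor for large $m$, and $D$ is big. So
$$
0<D^N=\sum_j m_j\,(D|_{D_j})^{N-1}.
$$
Since $\dim\mathbb P(B)=N-1$, some $D_j$ surjects onto $\mathbb P(B)$.
\end{proof}

\begin{corollary}\label{graph}
There is a dense Zariski open subset $B_W\subset B^\circ$ with the following property. For each $b\in B_W$ there are a point $a\in P_b$, an adapted chart at $a$, an integer $e\geq1$, and a holomorphic function $\psi(s,p)$ defined near $(0,b)$, such that $\psi(0,b)=q(a)$ and the graph $q=\psi(\lambda^{1/e},p)$ lies in $\lambda\cdot W$ for all small $\lambda>0$.
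\end{corollary}

\begin{proof}
The normalization of $\mathcal W$ has dimension $N+1$. By Proposition \ref{big}, some component $Z$ of its divisor $\{\lambda=0\}$ dominates $B$. On a dense Zariski open subset of $Z$ the following hold: the normalization and $Z$ are smooth, $h|_Z$ is \'etale with values in $B^\circ$, and all nearby points off $Z$ map to $\C^*\cdot W$. Let $B_W$ be a dense open subset of its image. At a point of this subset of $Z$ write $\lambda=s^e$, where $s$ is a local analytic equation for $Z$. Then $(s,p)$ are coordinates, and $q$ is a holomorphic function of them.
\end{proof}

\section{Comparing two Riemann surfaces}

In this section $X$ and $Y$ are arbitrary. We study the transition map between their Higgs moduli spaces, through $M^\circ$, as $\lambda\to0$.

\subsection{Growth of the monodromy}
We first need a converse to (\ref{gronwall}). It is a coarse but uniform version of the WKB estimates of \cite{KNPS}.

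\begin{proposition}\label{wkb}
For all small $\lambda$ and all $\rho\in M^\circ$ we have $\sup|\Phi|\leq C(1+\lambda\ell(\rho))$.
\end{proposition}

\begin{proof}
Otherwise there are $\lambda_i\to0$ and $\rho_i$ such that $m_i=\sup|\Phi_i|$ satisfies $m_i/(1+\lambda_i\ell(\rho_i))\to\infty$. We pass to subsequences freely. Put $R_i=m_i/\lambda_i$ and $\Psi_i=\Phi_i/m_i$. The flat connection is $d_{A_i}+R_i(\Psi_i+\lambda_i^2\Psi_i^*)$, and $1+\ell(\rho_i)=o(R_i)$. By (\ref{bochner}),
$$
\|\Psi_i\|\geq c,\qquad\int|\nabla_{A_i}\Psi_i|^2\leq C,\qquad\int|[\Psi_i,\Psi_i^*]|^2\to0 .
$$
Apply Chebyshev's inequality on the unit tangent bundle, whose measure is invariant under the geodesic flow. We find unit speed geodesics $\gamma_i:[-1,1]\to X$ along which $\int|\nabla_{A_i}\Psi_i|^2\leq C$, and such that at $t=0$ we have $[\Psi_i,\Psi_i^*]\to0$ and $|(\Psi_i+\Psi_i^*)(\dot\gamma_i)|\geq c$. In a parallel unitary frame along $\gamma_i$, flat sections solve $\dot w=R_i\beta_i(t)w$. The matrices $\beta_i$ are bounded in $C^{1/2}$, and $\beta_i(0)$ converges to a normal matrix $\beta$ with $\beta+\beta^*\neq0$.

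Let $V_i$ be the space of flat sections on the universal cover of $X$. Give it a hermitian norm in which the generators act with norm at most $e^{\ell(\rho_i)+1}$. For $1\leq j\leq n$ define
$$
u_i(x)=R_i^{-1}\log\max\{|w(x)| : w\in\Lambda^jV_i,\ |w|=1\}.
$$
These functions are uniformly Lipschitz, and each generator changes them by $o(1)$. Flat sections are holomorphic for $\db_{A_i}+\lambda_i\Phi_i^*$. The Chern curvature of this operator is $-(1+\lambda_i^2)[\Phi_i,\Phi_i^*]$, which is $O(m_i)=o(R_i)$ in $L^2$. So $\Delta u_i$ is bounded below by a function tending to zero in $L^2$. Lift $x_i=\gamma_i(0)$ to a fixed compact set. Any limit of $u_i-u_i(x_i)$ is a subharmonic function on the compact surface $X$, and hence is zero.

The singular value decomposition of evaluation at $x_i$ gives an orthonormal basis of $V_i$ such that, for every $j$, the wedge $w_{i,j}$ of its first $j$ vectors attains the maximum at $x_i$. Thus
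\begin{equation}\label{slow}
\log|w_{i,j}(\gamma_i(t))|\leq\log|w_{i,j}(x_i)|+o(R_i),\qquad|t|\leq1 .
\end{equation}
The unit vectors $w_{i,j}(x_i)/|w_{i,j}(x_i)|$ converge to decomposable vectors $w_j\in\Lambda^j\C^n$, which define a complete flag.

We claim that $(\beta+\beta^*)w_j=0$, where matrices act as derivations. Split $\Lambda^j\C^n$ into the positive and the non-positive spectral subspaces of $\beta+\beta^*$; both are $\beta$-invariant. Suppose that $w_j$ has a non-zero positive part, and write $w_{i,j}=w^++w^-$. Given $\eta>0$, there is $\delta>0$ such that for large $i$ and $0\leq t\leq\delta$,
$$
R_i^{-1}\tfrac{d}{dt}|w^+|\geq c|w^+|-\eta|w_{i,j}|,\qquad R_i^{-1}\tfrac{d}{dt}|w^-|\leq\eta|w_{i,j}| .
$$
Choose $y$ such that $|w^-|<y|w^+|$ at $t=0$ for all large $i$. If $\eta$ is small, this inequality is preserved, and $|w^+|$ grows at least like $e^{cR_it/2}$. This contradicts (\ref{slow}). Reversing time excludes a negative part, and the claim follows.

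So $\beta+\beta^*$ preserves the flag and has trace zero on each of its subspaces. Being hermitian, it vanishes. This is a contradiction.
\end{proof}

Combining this with (\ref{gronwall}), we see that \emph{on a subset of $M^\circ$ where the Higgs field for $X$ is bounded, the Higgs field for any other fixed Riemann surface is bounded, uniformly for small $\lambda$.}

\subsection{A volume estimate}
Fix a flat hermitian metric $\mathsf g_B$ on $B$, with K\"ahler form $\omega_B$, and a small number $\varepsilon>0$. We stretch the base directions by setting
$$
G_X=\mathsf g+\varepsilon^2\lambda^{-2}h^*\mathsf g_B,\qquad\tau_X=\omega+\varepsilon^2\lambda^{-2}h^*\omega_B .
$$
Thus $G_X$ is K\"ahler for $I$, with K\"ahler form $\tau_X$. Let $G$ and $\tau$ be the sums of these tensors over the four surfaces $X$, $Y$, $\overline X$, $\overline Y$.

\begin{proposition}\label{volume}
Let $\cU\Subset B^\circ$ be open. If $\varepsilon$ is small enough, then $\Vol_G(h^{-1}\cU)\leq C\lambda^{-2N}$ for all small $\lambda$.
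\end{proposition}

\begin{proof}
Let $\chi$ be the pullback of a cutoff function with compact support in $B^\circ$, equal to $1$ on $\cU$. All integrals below are over the support of $\chi$, which is compact in $M^\circ$. On it the four Higgs fields are uniformly bounded.

Assume $\lambda\leq\varepsilon$. Since $|I_\lambda-I|_{\mathsf g}\leq2\lambda$ and $|dh|_{\mathsf g}\leq C$, the operator $I_\lambda-I$ has norm $O(\varepsilon)$ for $G_X$. The same holds for the other three surfaces. Let $\widehat G_X$ and $\widehat G$ be the hermitian parts of $G_X$ and $G$ for the complex structure of $M^\circ$. Then $\tau_X$ is within $O(\varepsilon)$ of the fundamental form of $\widehat G_X$, in the norm $\widehat G_X$, and likewise for $\tau$ and $\widehat G$. The implied constants do not depend on $\varepsilon$ or $\lambda$.

Put $m=2N$. Let $\mu_1\geq\dots\geq\mu_m\geq1$ be the eigenvalues of $\widehat G$ relative to $\widehat G_X$, let $\Pi_k=\mu_1\cdots\mu_k$, and let $dV$ be the volume form of $\widehat G_X$. A form of degree $r$ and of $\widehat G$-norm one has $\widehat G_X$-norm at most $C$ times the product of the first $r$ terms of the sequence $\sqrt{\mu_1},\sqrt{\mu_1},\sqrt{\mu_2},\sqrt{\mu_2},\dots$. Hence
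$$
\tau^k\wedge\tau_X^{m-k}\geq(c-C\varepsilon)\Pi_k\,dV .
$$
We now fix $\varepsilon$ so that the coefficient is positive.

Two of the four surfaces have each orientation, so the terms $\Re\Omega$ in (\ref{forms}) cancel. Using the standard primitives of the forms $\omega_B$, we obtain $\tau=d\vartheta$ with $|\vartheta|_G\leq C/\lambda$. On the other hand $|d\chi|_{G_X}\leq C\lambda$. Therefore
$$
|d\chi\wedge\vartheta\wedge\tau^{k-1}\wedge\tau_X^{m-k}|\leq C\,\Pi_{k-1}\sqrt{\mu_k}\,dV=C(\Pi_{k-1}\Pi_k)^{1/2}dV .
$$
Stokes' theorem gives $\int\chi^{2k}\Pi_k\,dV\leq C\int\chi^{2k-1}(\Pi_{k-1}\Pi_k)^{1/2}dV$. By Cauchy--Schwarz,
$$
\int\chi^{2k}\Pi_k\,dV\leq C\int\chi^{2k-2}\Pi_{k-1}\,dV .
$$
By induction $\int\chi^{2m}\Pi_m\,dV\leq C\int dV\leq C\lambda^{-2N}$. Since $\Pi_m\,dV$ is the volume form of $\widehat G$, this concludes the proof.
\end{proof}

\subsection{Good points}
Fix $\cU$ and $\varepsilon$ as in Proposition \ref{volume}. Let $\mathbb B(b,r)$ denote a ball in $B$.

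\begin{definition}
Let $\cK\subset\cU$ and $\cK'\subset B'^\circ$ be compact, and let $\Lambda>0$. A point $\rho\in M^\circ$ is \emph{good} at the parameter $\lambda$ if $h(\rho)\in\cK$, $h'(\rho)\in\cK'$, and
\begin{equation}\label{maximal}
\Vol_G\,h^{-1}\big(\cU\cap\mathbb B(h(\rho),r)\big)\leq\Lambda(r/\lambda)^{2N}\quad\text{for all }r>0 .
\end{equation}
\end{definition}

\begin{lemma}\label{most}
Let $\cN\subset B$ be a null set, let $B_1\subset B^\circ$ and $B_1'\subset B'^\circ$ be dense Zariski open subsets, and let $\eta>0$. We can choose $\cK\subset B_1\setminus\cN$, $\cK'\subset B_1'$ and $\Lambda$ so that, for all small $\lambda$, the points of $h^{-1}\cU$ which are not good have $\vol<\eta$.
\end{lemma}

\begin{proof}
On $\cU$ the measure $h_*\vol$ is comparable to Lebesgue measure. The choice of $\cK$ is possible by inner regularity. By Proposition \ref{volume} and the Hardy--Littlewood maximal inequality, (\ref{maximal}) fails only over a set of Lebesgue measure at most $C/\Lambda$. Finally, the image of $h^{-1}\cU$ in $\cM'$ lies in a set where $h'$ is bounded, and this set does not depend on $\lambda$. It has finite volume, and $h'^{-1}(B_1')$ has full measure in it. Since the transition map preserves $\vol$, any large enough $\cK'$ will do.
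\end{proof}

\subsection{The affine model}\label{model}
Let $\lambda_i\to0$, and let $\rho_i$ be good at $\lambda_i$. Assume that $b_i=h(\rho_i)\to b$ and $b_i'=h'(\rho_i)\to b'$, and put $P=P_b$, $P'=P'_{b'}$. Choose a smooth trivialization $\mathsf t$ of $h$ near $b$, with $\mathsf t(b,a)=a$ for $a\in P$. On larger and larger subsets of $\cA=B\times P$ we obtain embeddings
$$
\iota_i(z,a)=\mathsf t(b_i+\lambda_iz,a)\in\cM\cong M^\circ .
$$
Where $|\lambda_iz|$ is small, $\iota_i^*G_X$ is uniformly equivalent to a fixed product metric on $\cA$.

In an adapted chart, $p_\alpha=h+\lambda u_\alpha$ for real $\lambda$, with $u_\alpha$ smooth. The functions $((p_\alpha-b_i)/\lambda_i,\,q_\alpha)$ are holomorphic coordinates on $M^\circ$. Their pullbacks by $\iota_i$ converge smoothly to $(z+u_\alpha(a),\,q_\alpha(a))$, and we give $\cA$ the complex structure defined by these charts.

The differences $u_\alpha-u_\beta$ are holomorphic on $P$, since $p_\alpha-p_\beta$ is divisible by $\lambda$. So the forms $\db u_\alpha$ glue, and we can write them as $\db(l(\bar q)+w)$. Here $q$ is a linear coordinate on the universal cover of $P$, the map $l$ is linear, and $w$ is smooth on $P$. Then $(q,\,z+l(\bar q)+w)$ are global holomorphic coordinates on the universal cover of $\cA$. In these coordinates
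$$
\cA=\C^{2N}/\Gamma,
$$
where $\Gamma=H_1(P,\mathbb Z)$ acts by translations. The projection $\mathrm{pr}:\cA\to P$ is affine, and the product metric is equivalent to the Euclidean one. We define $\iota_i'$ and $\cA'$ in the same way for $Y$.

\begin{proposition}\label{affine}
A subsequence of the maps $F_i=\iota_i'^{-1}\circ\iota_i$ converges smoothly on compact sets to a holomorphic affine map $F:\cA\to\cA'$. The induced map $L=F^*:H'_{b'}\to H_b$ is an isomorphism defined over $\Q$, and it multiplies the polarization by $e_Xe_Y$. If $e_X=e_Y$, then $Lv'(b')=v(b)$.
\end{proposition}

\begin{proof}
Let $\cA_r=\{|z|\leq r\}$. By (\ref{maximal}), $\Vol_G\,\iota_i(\cA_r)\leq\Lambda r^{2N}$ for large $i$.

\emph{Step 1: $F_i(\cA_r)$ is bounded.} The charts above show that every point with $h$ near $\cK$ is the centre of a holomorphic coordinate ball of fixed radius, on which $G_X$ is uniformly equivalent to the Euclidean metric. The same holds for $Y$ and $\cK'$. Suppose that a point satisfies both conditions, and apply Lelong's lower bound for the volume of an analytic set to the diagonal in the product of the two balls. We obtain a neighbourhood of the point with $\Vol_G\geq c$, on which $h/\lambda_i$ and $h'/\lambda_i$ vary by at most a constant $C_1$.

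The function $|h'-b_i'|/\lambda_i$ vanishes at $\rho_i$, which lies in the connected set $\iota_i(\cA_r)$. If it reaches the value $3C_1j$ there, with $j$ fixed and $i$ large, we find $j$ disjoint neighbourhoods as above inside $\iota_i(\cA_{r+C_1})$. So $cj\leq\Lambda(r+C_1)^{2N}$. Therefore $F_i$ is defined on $\cA_r$ for large $i$, and takes values in a compact set independent of $i$.

\emph{Step 2: convergence.} In the notation of Proposition \ref{volume}, $|dF_i|^2\leq C\mu_1\leq C\Pi_m$. Hence
\begin{equation}\label{energy}
\int_{\cA_r}|dF_i|^2\leq Cr^{2N}
\end{equation}
for large $i$, with $C$ independent of $r$. On a ball in $\cA$, lift $F_i$ to $\C^{2N}$ so that its mean value is bounded. The lifts are bounded in $W^{1,2}$. Since the complex structures converge, they satisfy $|\db F_i|\leq\delta_i|dF_i|$ with $\delta_i\to0$.

Apply the Calder\'on--Zygmund inequality $\|df\|_{L^p}\leq C_p\|\db f\|_{L^p}$ to $F_i$ times a cutoff, and absorb the term containing $\delta_i$. We see that a local $L^p$ bound implies a local $W^{1,p}$ bound. By the Sobolev inequality we reach $p>4N$ in finitely many steps. So a subsequence converges locally uniformly. The maps $F_i$ are holomorphic in charts which converge smoothly, so the convergence is smooth and the limit $F$ is holomorphic.

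\emph{Step 3: $F$ is affine.} In linear coordinates, the entries of $dF$ are $\Gamma$-periodic entire functions on $\C^{2N}$. For $r\geq1$, a Euclidean ball of radius $r$ maps into $\cA_{Cr}$ with multiplicity at most $Cr^{2N}$. By (\ref{energy}), the mean of $|dF|^2$ over these balls is bounded. The mean value inequality and Liouville's theorem show that $dF$ is constant.

\emph{Step 4: cohomology.} By (\ref{forms}), the form $e_X\omega-e_Y\omega'$ is exact on $M^\circ$. Restricting it to $\iota_i(\{0\}\times P)$ gives $e_X[\omega|_P]=e_YF^*[\omega'|_{P'}]$. Both classes are non-degenerate, which proves the claims on $L$ and the polarization. If $e_X=e_Y$, then $\Im\theta-\Im\theta'$ is closed on $M^\circ$ by (\ref{forms}). Its restriction to the smooth fibres of $h$ is a monodromy invariant class, which is zero by Lemma \ref{mono}. Restricting to $\iota_i(\{0\}\times P)$ and letting $i\to\infty$, we get $v(b)=Lv'(b')$.
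\end{proof}

\begin{proposition}\label{meet}
Let $W\subset\dR(X)$ and $W'\subset\dR(Y)$ be smooth algebraic Lagrangians. In the setting of Proposition \ref{affine}, assume that $b\in B_W$, that $b'\in B'_{W'}$, and that $J-LJ'L^{-1}$ is invertible. Then for all large $i$ in the subsequence, $W$ and $W'$ meet transversely at a point $\rho_i^*$ with $|h(\rho_i^*)-b_i|=O(\lambda_i)$.
\end{proposition}

\begin{proof}
Let $f=\mathrm{pr}'\circ F$. The map $(\mathrm{pr},f):\cA\to P\times P'$ lifts to an affine endomorphism of $\C^{2N}$. Its linear part sends the real span of $\Gamma$ onto the graph of the transpose $H_1(P,\R)\to H_1(P',\R)$ of $L$. The assumption on $J$ says that this graph contains no complex line. Having real dimension $2N$, it spans $\C^{2N}$. So the linear part is invertible, and $f$ maps each fibre of $\mathrm{pr}$ onto $P'$ by a local biholomorphism.

Let $(a,e,\psi)$ and $(a',e',\psi')$ be given by Corollary \ref{graph}. For $\zeta$ in any fixed ball of $B$ and $i$ large, the point
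$$
\lambda=\lambda_i,\qquad p=b_i+\lambda_i\zeta,\qquad q=\psi(\lambda_i^{1/e},p)
$$
of $\Hod$ defines a point $w_i(\zeta)\in W$, holomorphic in $\zeta$. The maps $\iota_i^{-1}w_i$ converge to the parametrization $w(\zeta)=(\zeta-u_\alpha(a),a)$ of the fibre over $a$. Choose $\zeta_0$ with $f(w(\zeta_0))=a'$. For $\zeta$ near $\zeta_0$, evaluate the function $q'-\psi'(\lambda_i^{1/e'},p')$ at $w_i(\zeta)$. The resulting holomorphic maps converge uniformly to $q'(f(w(\zeta)))-q'(a')$, which has a non-degenerate zero at $\zeta_0$. So they have non-degenerate zeros $\zeta_i\to\zeta_0$. We take $\rho_i^*=w_i(\zeta_i)$.
\end{proof}

\section{Transversality of Hodge structures}

If $e_X\neq e_Y$, the last assumption of Proposition \ref{meet} always holds, because $\langle w,Jw\rangle>0>\langle w,LJ'L^{-1}w\rangle$ for $w\neq0$. In this section we assume $e_X=e_Y$. We show that the assumption holds almost everywhere that $Q$ and $Q'$ differ, and that they do differ on a large set when $X$ and $Y$ are distinct.

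\subsection{Degenerate pairs and Ax--Schanuel}
We use the following case of \cite[Theorem 1.1]{BT}. Let $S$ be a smooth variety carrying a polarized integral variation of Hodge structure of weight one, with Zariski dense symplectic monodromy. Let $Z$ be a subvariety of codimension $r$ in the Lagrangian Grassmannian. Suppose that a branch of the period map sends a connected complex submanifold of dimension greater than $\dim S-r$ into $Z$. Then this submanifold lies in a proper weakly special subvariety of $S$.

Recall that the Hodge generic points form the complement of countably many proper subvarieties. Since the symplectic group is almost simple, a proper weakly special subvariety through a Hodge generic point lies in a fibre of the period map.

\begin{proposition}\label{generic}
There is a null set $\cN\subset B^\circ$ with the following property. Let $b\in B^\circ\setminus\cN$ and $b'\in B'^\circ$. Let $L:H'_{b'}\to H_b$ be a symplectic isomorphism defined over $\Q$, with $Lv'(b')=v(b)$. If $Q(b)\neq Q'(b')$, then $J-LJ'L^{-1}$ is invertible.
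\end{proposition}

\begin{proof}
Cover $B^\circ$ and $B'^\circ$ by countably many balls on which $v$ and $v'$ are coordinates. Fix balls $U$ and $U'$ and a rational symplectic $L$, and use $L$ to identify $H'$ with $H$. On a connected component $V$ of $v(U)\cap v'(U')$, the quantities $\xi,\xi',J,J',Q,Q'$ are real analytic functions of $v$. There are countably many such data. Let $\cN$ be the union of the zero sets of those functions $\det(J-J')$ which do not vanish identically.

It remains to show that $Q=Q'$ on $V$ when $\det(J-J')$ vanishes identically. By (\ref{special}) it suffices to show that $\Theta=\xi-\xi'$ is zero. Suppose not, and pass to a small open set where $\Theta\neq0$ and $d\Theta=J-J'$ has constant rank. The kernel $\mathsf K$ of $J-J'$ is non-zero and $J$-invariant. It does not contain $v$, because $(J-J')v=\Theta$. So it has complex dimension $k$ with $0<k<N$, and it meets the tangent space $\R v+\R Jv$ of the $\C^*$-orbit only in $0$.

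The map $J-J'$ is infinitesimally symplectic. Hence $\mathsf K$ is the symplectic orthogonal of its image, that is, of the tangent space to the image of $\Theta$. It follows that $\mathsf K$ is constant along the fibres of $\Theta$; this is the classical argument of Hartman--Nirenberg \cite{HN}. Choose a fibre through a Hodge generic point. It is a complex submanifold of $B^\circ$ of dimension $k$, along which the Hodge structure respects the fixed splitting $H=\mathsf K\oplus\mathsf K^\perp$.

The period map is locally constant on $\C^*$-orbits. We thus obtain a complex submanifold of dimension $k+1$ which is mapped into the product of the Lagrangian Grassmannians of $\mathsf K_\C$ and $\mathsf K_\C^\perp$. This product has codimension $k(N-k)$, and $k+1>N-k(N-k)$. By Ax--Schanuel and Lemma \ref{mono}, our submanifold lies in a fibre of the period map. These fibres have dimension one, by the same lemma, and this is a contradiction.
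\end{proof}

\subsection{An energy comparison}

\begin{proposition}\label{teich}
Assume that $X$ and $Y$ are distinct. There is a non-empty open set $\cU\Subset B^\circ$ such that, for every $\lambda\in(0,1]$, the inequality $Q(h)\geq Q'(h')+1$ holds on at least half of the volume of $h^{-1}\cU$.
\end{proposition}

\begin{proof}
A hermitian metric on a flat bundle has an energy, which is the squared $L^2$-norm of the self-adjoint part of the connection. It depends on the conformal structure. The self-adjoint part of $\nabla_\lambda$ is $\kappa(\Phi+\Phi^*)$, and we normalize so that its energy on $X$ is $\kappa^2\|\Phi\|^2$. For $\lambda=1$ the metric is harmonic and minimizes the energy \cite{Co}. Write $h_1'(\rho)$ for the value of $h'$ at the parameter $1$. By (\ref{henrici}), \emph{every metric on the flat bundle $\rho$ has energy at least $Q'(h_1'(\rho))$ on $Y$.}

The Teichm\"uller map $X\to Y$ is bi-Lipschitz. Its Beltrami coefficient is $k\bar\phi/|\phi|$, with $0<k<1$ and $\phi$ a holomorphic quadratic differential. Transport to $Y$ the metric associated with $X$ at the parameter $\lambda$. Its energy on $Y$ is
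$$
\frac{\kappa^2}{1-k^2}\Big((1+k^2)\|\Phi\|^2-2k\Re\int\frac{\bar\phi}{|\phi|}\tr\Phi^2\Big).
$$
Define $\mathcal E(h)$ by omitting the factor $\kappa^2$ and replacing $\|\Phi\|^2$ by $Q(h)$. This function on $B$ is continuous, and homogeneous of degree two under positive scalars. At the point with eigenvalues $\sqrt\phi,-\sqrt\phi,0,\dots,0$ we have $\mathcal E=\frac{1-k}{1+k}Q$. So there are $\delta>0$ and a ball $\cU_1\Subset B^\circ$ on which $\mathcal E<1-\delta$ and $Q>1+\delta$.

Let $\cU=\sqrt s\cdot\cU_1$ with $s$ large, so that $Q\geq s+1$ on $\cU$. By (\ref{henrici}), the transported metric has energy at most $\kappa^2s$ at all points of $h^{-1}\cU$. Likewise, the metric associated with $Y$ at the parameter $\lambda$ has energy at most $\kappa^2s$ wherever $Q'(h')\leq s-C\sqrt s$. Therefore
\begin{equation}\label{inclusion}
h^{-1}\cU\;\cup\;\{Q'(h')\leq s-C\sqrt s\}\;\subset\;\{Q'(h'_1)\leq\kappa^2s\}.
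\end{equation}

Scaling $\Phi$ by $t$ multiplies $\vol$ by $|t|^{2N}$. So $\vol(h^{-1}\cU)=c_1s^N$ and $\vol\{Q'(h')\leq s\}=c_2s^N$, where $c_1$ and $c_2$ are positive and finite. On $M^\circ$, the measure $\vol$ at the parameter $\lambda$ is $\kappa^{-2N}$ times the measure at the parameter $1$. Thus the right-hand side of (\ref{inclusion}) has volume $c_2s^N$. It follows that the part of $h^{-1}\cU$ where $Q'(h')>s-C\sqrt s$ has volume at most
$$
c_2\big(s^N-(s-C\sqrt s)^N\big).
$$
For large $s$ this is less than $c_1s^N/2$, independently of $\lambda$.
\end{proof}

\section{Simultaneous uniformization}\label{final}

We can now assemble the proof of our main result.

\begin{theorem}\label{main}
Let $X$ and $Y$ be distinct marked Riemann surfaces, and let $W\subset\dR(X)$ and $W'\subset\dR(Y)$ be algebraic Lagrangians. For all large $t$ they meet transversely in at least $c\,t^{2N}$ points with $\ell\leq t$. The intersection is Zariski dense in $W$ and in $W'$.
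\end{theorem}

\begin{proof}
We may replace $W$ and $W'$ by their smooth loci. If $e_X\neq e_Y$, let $\cU\Subset B^\circ$ be any ball, let $\cN=\varnothing$, and let $\mathcal P_\lambda=h^{-1}\cU$. If $e_X=e_Y$, take $\cU$ from Proposition \ref{teich} and $\cN$ from Proposition \ref{generic}, and let $\mathcal P_\lambda$ be the subset of $h^{-1}\cU$ where $Q(h)\geq Q'(h')+1$. By Lemma \ref{most} we can choose $\cK\subset B_W\setminus\cN$, $\cK'\subset B'_{W'}$ and $\Lambda$ so that the good points of $\mathcal P_\lambda$ have $\vol\geq c$ for all small $\lambda$.

Consider any sequence of good points $\rho_i\in\mathcal P_{\lambda_i}$ with $\lambda_i\to0$. A subsequence has a limit $(b,b',L)$ as in Proposition \ref{affine}, with $b\in\cK$ and $b'\in\cK'$. The map $J-LJ'L^{-1}$ is invertible. For opposite orientations this is automatic. For equal orientations it follows from Proposition \ref{generic}, since $Q(b)\geq Q'(b')+1$. So Proposition \ref{meet} applies to the subsequence.

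It follows that there is $r>0$ with the following property: for all small $\lambda$ and every good $\rho\in\mathcal P_\lambda$, there is a transverse intersection point $\rho^*$ with $|h(\rho^*)-h(\rho)|\leq r\lambda$. Indeed, otherwise we could choose a sequence violating this with $r=i$. The balls $\mathbb B(h(\rho^*),r\lambda)$ then cover a set of Lebesgue measure at least $c$. So there are at least $c\lambda^{-2N}$ points $\rho^*$, and by (\ref{gronwall}) they satisfy $\ell\leq C/\lambda$. Taking $\lambda=C/t$ gives the count.

Every non-empty Zariski open subset of an algebraic Lagrangian is again an algebraic Lagrangian, and this proves the density.
\end{proof}

\subsection{Bundles with a common local system}

\begin{corollary}\label{bundles}
Let $E$ and $E'$ be holomorphic bundles of rank $n\geq2$ on distinct marked Riemann surfaces $X$ and $Y$. They are induced by a common irreducible local system if and only if
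\begin{enumerate}
\item each admits a holomorphic connection with irreducible monodromy, and
\item $\det E$ and $\det E'$ are induced by a common local system of rank one.
\end{enumerate}
In that case there are infinitely many such local systems. If the orientations are opposite, then (1) implies (2).
\end{corollary}

\begin{proof}
The conditions are clearly necessary. Conversely, twist by an $n$-th root of the local system in (2), so that both determinants become trivial. The connections on $E$ which induce the trivial connection on $\det E$ form an affine space over $H^0(K_X\otimes\mathrm{End}_0E)$. By (1), after adding a scalar one-form, the irreducible ones form a non-empty Zariski open subset.

The fibres of the map from this subset to $\dR(X)$ are the orbits of the automorphisms of $E$ of determinant one, which act with finite stabilizers. So the image is an irreducible constructible set of dimension
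$$
h^0(K_X\otimes\mathrm{End}_0E)-h^0(\mathrm{End}_0E)=N .
$$
Its tangent vectors at a general point are represented by $(1,0)$-forms, so $\Omega$ vanishes on it. It therefore contains an algebraic Lagrangian. The same holds for $E'$, and Theorem \ref{main} applies.

Finally, (1) forces both degrees to be zero. If the orientations are opposite, a non-zero class $\alpha\in H^1(\Sigma,\C)$ cannot be holomorphic on both surfaces, because of the sign of $i\int\alpha\wedge\bar\alpha$. So $H^1(\Sigma,\C)\to H^1(X,\mathcal O)\oplus H^1(Y,\mathcal O)$ is an isomorphism, and (2) follows.
\end{proof}

\subsection{Stable bundles, opers and differential systems}
We conclude with three special cases. Throughout, $X$ and $Y$ are distinct.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item Any two stable bundles of rank $n$ with trivial determinant on $X$ and $Y$ are induced by infinitely many common irreducible local systems.
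\item Infinitely many points of $M$ are the monodromy of an $\SL_n$-oper on $X$ and also of an $\SL_n$-oper on $Y$.
\item Infinitely many irreducible points of $M$ are the monodromy of a holomorphic $\mathfrak{sl}_n$-system on the trivial bundle over $X$ and also over $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
A stable bundle of degree zero has an irreducible unitary flat connection \cite{NS}, which gives (1). For a fixed theta characteristic, the $\SL_n$-opers are exactly the connections on one fixed bundle, and they are irreducible \cite{BD}. This gives (2).

For (3), take linearly independent holomorphic one-forms $\alpha_1,\alpha_2$, and matrices $\beta_1,\beta_2\in\mathfrak{sl}_n$ without a common proper non-zero invariant subspace. A subbundle preserved by $d+\beta_1\alpha_1+\beta_2\alpha_2$ has degree zero, so it is constant, and hence is zero or everything. Thus the trivial bundle has an irreducible connection, and Corollary \ref{bundles} applies.
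\end{proof}

\begin{remark}
For $n=2$, part (2) recovers the infinitude statement of \cite[Theorem B]{Ba2}, with a polynomial lower bound. Part (3) concerns the monodromy map on pairs consisting of a marked Riemann surface and an irreducible system. In genus two and rank two this map is a local diffeomorphism \cite{CDHL}. Our result shows that in every genus and rank it is far from injective: the images of the systems on any two distinct surfaces have infinitely many points in common.
\end{remark}

\begin{thebibliography}{CDHL}

\bibitem[Ba1]{Ba1} S. Baba, \emph{Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal. 33 (2023).

\bibitem[Ba2]{Ba2} S. Baba, \emph{Intersection of holonomy varieties of $\C\mathrm P^1$-structures}, arXiv:2502.11322.

\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

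\bibitem[Bar]{Bar} D. Baraglia, \emph{Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations}, Math. Ann. 370 (2018).

\bibitem[BH]{BH} D. Baraglia and Z. Huang, \emph{Special K\"ahler geometry of the Hitchin system and topological recursion}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.

\bibitem[BS]{BS} G. Bellamy and T. Schedler, \emph{Symplectic resolutions of character varieties}, Geom. Topol. 27 (2023).

\bibitem[Be]{Be} L. Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[BM]{BM} W. D. Brownawell and D. Masser, \emph{Zero estimates with moving targets}, J. London Math. Soc. 95 (2017).

\bibitem[CDHL]{CDHL} G. Calsamiglia, B. Deroin, V. Heu and F. Loray, \emph{The Riemann--Hilbert mapping for $\mathfrak{sl}_2$ systems over genus two curves}, Bull. Soc. Math. France 147 (2019).

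\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[dCZ]{dCZ} M. A. de Cataldo and S. Zhang, \emph{Projective completion of moduli of $t$-connections on curves in positive and mixed characteristic}, Adv. Math. 401 (2022).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Fl]{Fl} C. Florentino, \emph{Schottky uniformization and vector bundles over Riemann surfaces}, Manuscripta Math. 105 (2001).

\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).

\bibitem[Go]{Go} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gr]{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[HN]{HN} P. Hartman and L. Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. 81 (1959).

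\bibitem[He]{He} P. Henrici, \emph{Bounds for iterates, inverses, spectral variation and fields of values of non-normal matrices}, Numer. Math. 4 (1962).

\bibitem[Hi1]{Hi1} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[Hi2]{Hi2} N. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).

\bibitem[KS]{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloq. Publ. 45, 1999.

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

\bibitem[NS]{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).

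\bibitem[Si1]{Si1} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 and 80 (1994).

\bibitem[Si2]{Si2} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[Ta]{Ta} L. Takhtajan, \emph{Goldman form, flat connections and stable vector bundles}, Enseign. Math. 68 (2022).

\end{thebibliography}

\end{document}
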